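# Polynomial Sensitivity Lower Bounds via Hidden Phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** An algorithm has low sensitivity if deleting one constraint moves its output only slightly in Hamming distance. We give a general scheme that turns a hypergraph of large girth into a polynomial lower bound on average sensitivity, by planting a solution through continuous hidden variables.

Applied to an integrality gap, the scheme shows that, for every Max CSP, beating the basic LP relaxation requires average sensitivity $n^{\Omega(1)}$. Thus no algorithm of subpolynomial sensitivity, whatever its running time, beats the ratio $1/2$ for Max Cut. We prove the same for the ratio $2$ for vertex cover.

For Max Cut we also locate the exponent. At ratio $1/2+\varepsilon$, the optimal sensitivity is $n^{\varepsilon^{\Theta(1)}}$. The guarantee that semidefinite programming gives for cuts of value $1/2+\gamma$ can be met with sensitivity $O_\gamma(\sqrt{n\log n})$, and the exponent $1/2$ is optimal as $\gamma\to0$.

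As a further application, constant-depth circuits of polynomial size cannot beat the basic LP for any CSP.

## 1 Introduction

The *sensitivity* of an algorithm is the earth mover's distance between its outputs before and after one input element is deleted. The element may be the worst one or, for *average sensitivity*, a random one [VY23].

Fleming and Yoshida [FY26] proved the first polynomial lower bounds for approximation algorithms, using PCPs. Fleming, Hopkins and Yoshida [FHY26] extended them to low-soundness Label Cover and to covering problems. Yoshida and Zhang [YZ26] used locally testable codes to obtain linear bounds for $(1-\varepsilon)$-approximation of Max E3LIN2 and Max Cut. These results leave three basic questions open.

- The bounds for Max Cut and vertex cover concern ratios close to $1$. Which ratios can a stable algorithm achieve? Is there a Goemans–Williamson algorithm with polylogarithmic sensitivity?
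- On satisfiable instances of bounded-width Boolean CSPs, such as bipartite graphs, average sensitivity $O(\log n)$ suffices [WY26]. Does this survive a small constant amount of noise?
- Where linear sensitivity is not needed, what is the right exponent?

We answer the first two questions and determine the exponent for a natural problem. The lower bounds are unconditional and hold on bounded-degree instances.

### 1.1 Our Contributions

**Sensitivity lower bounds for all CSPs.** Write $\mathrm{opt}(J)$ for the largest fraction of constraints of $J$ that can be satisfied, and $\mathrm{lp}(J)$ for the value of its basic LP relaxation. Our main theorem converts a single integrality gap instance into a polynomial lower bound.

**Theorem 1.1.** *Let $J$ be an instance of a Max CSP with $\mathrm{lp}(J)=c$ and $\mathrm{opt}(J)=s$, and let $\varepsilon>0$. There are $\delta>0$ and $D$ such that the following holds for all large $n$. If an algorithm achieves expected value at least $s+\varepsilon$ on every $n$-variable instance of degree at most $D$ and optimum at least $c-\varepsilon$, then its average sensitivity is at least $n^\delta$ on one of these instances.*

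For a constraint language $\Gamma$, let $\alpha_\Gamma=\inf_J \mathrm{opt}(J)/\mathrm{lp}(J)$. This ratio is $1/2$ for Max Cut and Max DiCut, and $3/4$ for Max 2SAT. Semidefinite programming beats all three in polynomial time.

**Corollary 1.2.** *For $\alpha>\alpha_\Gamma$, every $\alpha$-approximation algorithm has average sensitivity $n^{\Omega(1)}$. For $\alpha<\alpha_\Gamma$, some $\alpha$-approximation algorithm has worst-case sensitivity $O(1)$.*

So allowing sensitivity $n^{o(1)}$ gives no better ratio than allowing a constant. The second statement adapts known techniques [Yos11, RS09] and is proved in Appendix A for completeness.

**The sensitivity exponent of Max Cut.** The exponent in Theorem 1.1 must depend on the gap.

**Theorem 1.3.** *Let $\varepsilon>0$ be a sufficiently small constant. Every $(1/2+\varepsilon)$-approximation algorithm for Max Cut has average sensitivity $n^{\Omega(\varepsilon^2/\log(1/\varepsilon))}$, even on graphs with a cut of value $1-\varepsilon$. Some $(1/2+\varepsilon)$-approximation algorithm has worst-case sensitivity $O_\varepsilon(n^{O(\sqrt\varepsilon)})$.*

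Charikar and Wirth [CW04] find a cut of value $1/2+\Omega(\gamma/\log(1/\gamma))$ whenever one of value $1/2+\gamma$ exists. For this guarantee the optimal exponent tends to exactly $1/2$.

**Theorem 1.4.** *Let $0<\beta<1/6$, let $\gamma>0$ be sufficiently small, and consider graphs with a cut of value at least $1/2+\gamma$.*

1. *Achieving expected value $1/2+\gamma^{1+\beta}$ requires average sensitivity $\Omega(n^{1/2-3\beta})$.*
2. *Expected value $1/2+\gamma/(16\ln(4/\gamma))$ can be achieved with worst-case sensitivity $O(\sqrt{n\log n/\gamma})$.*

*Moreover, on all graphs, the ratio $\alpha_{\rm GW}-\varepsilon$, where $\alpha_{\rm GW}\approx0.878$, can be achieved with worst-case sensitivity $O(\sqrt{n\log n/\varepsilon})$.*

**Other combinatorial problems.** Vertex cover has a $2$-approximation with sensitivity $O(1)$ [CHK16, VY23]. The polynomial lower bound of [FY26] holds for some ratio $1+\varepsilon$. We close this gap.

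**Theorem 1.5.** *For every $\varepsilon>0$, every $(2-\varepsilon)$-approximation algorithm for minimum vertex cover has average sensitivity $n^{\Omega(1)}$. So does every $\varepsilon$-approximation algorithm for maximum independent set.*

**Circuit consequences.** Yoshida and Zhang ruled out randomized $AC^0$ circuits that nearly satisfy satisfiable E3SAT formulas. We obtain such a bound for every CSP and every ratio beyond the LP. Here the input is a list of constraints, each with a bit saying whether it is present.

**Corollary 1.6.** *For $\alpha>\alpha_\Gamma$ there is $\delta>0$ such that, for each fixed $h\ge2$, randomized depth-$h$ circuits that output an $\alpha$-approximate assignment need size $\exp(\Omega(n^{\delta/(h-1)}))$.*

### 1.2 Proof Overview

**Stable algorithms cannot overfit.** We start from a *host* instance $H$ with large girth and small optimum. We then choose a random subinstance $I$ that has a good planted solution. We show that a stable algorithm, run on $I$, scores about as well on the unseen constraints of $H$ as on $I$. Since $H$ has no good assignment, the algorithm must do badly on $I$.

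**Continuous planting.** Every variable receives a hidden point on a torus, its *phase*. A constraint is kept with probability proportional to a smooth function $W$ of its phases, which is unchanged when they are all shifted together. Continuity matters: majority votes can absorb a small perturbation of discrete labels, but an estimate of a phase has to respond to small shifts.

**Expansion along paths.** By shift invariance, a derivative of $W$ at one variable can be traded for derivatives at the other variables of the constraint. Integration by parts therefore moves a derivative one step through $H$.

A constant may be subtracted from $W$ before each step. This shrinks the weight of the step by a factor $\rho<1$. After $\ell=\Theta(\log n)$ steps, the correlation between the output and the phases is at most $O(\rho^\ell)$ times the sensitivity. A constant correlation then forces sensitivity $\Omega(\rho^{-\ell})=n^{\Omega(1)}$.

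**The exponent $1/2$.** On a host of average degree $\Delta$, we can take $\rho$ close to $\Delta^{-1/2}$ and $\ell$ close to $\log_\Delta n$. This makes $\rho^{-\ell}$ close to $\sqrt n$.

### 1.3 Related Work and Discussion

**The basic LP in other models.** The same relaxation governs constant-time algorithms [Yos11], constant levels of the Sherali–Adams hierarchy [GT17], and multi-pass streaming [FMW25]. Those models restrict access to the input or the form of the computation, whereas our algorithms are unrestricted in both respects. Theorem 1.3 parallels the Sherali–Adams bounds for Max Cut in [CMM09, HST20].

**Origins of the techniques.** That stability prevents overfitting is a classical principle in learning theory [BE02]. Our planted model is a relative of angular synchronization [Sin11]. Integration by parts along a continuous symmetry is the idea behind local Ward identities [AS80].

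Our algorithms use matrix entropy [AK07], stability through regularization [LVYZ24], signed random walks [KS11], and correlated sampling [KT02]. We do not analyze their running times.

**Limits and open problems.** The loss of $\varepsilon$ in the completeness of Theorem 1.1 is necessary, by the algorithms of [WY26]. Our bounds do not supersede the linear bounds of [YZ26]. We do not determine the power of $\varepsilon$ in Theorem 1.3, or the best ratio achievable with sensitivity $o(n)$.

## 2 Preliminaries

### 2.1 Constraint Satisfaction Problems

A *constraint language* $\Gamma$ is a finite set of nonzero predicates of arity at most $k$ over a finite alphabet $\Sigma$, with $|\Sigma|\ge2$. An instance $I$ is a multiset of constraints, each applying a predicate to distinct variables. The *degree* of a variable is the number of constraints containing it. The *value* $\mathrm{val}_I(x)$ is the fraction of constraints satisfied by $x$.

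The *basic LP* chooses a distribution $y_v$ on $\Sigma$ for each variable $v$. For each constraint $C$, it also chooses a distribution $\mu_C$ on local assignments whose marginals are the $y_v$. It maximizes the average over $C$ of the probability that $\mu_C$ satisfies $C$.

### 2.2 Sensitivity

For two random assignments, $\mathrm{EMD}$ is the least expected Hamming distance over all couplings. The *worst-case* and *average sensitivity* of an algorithm $\mathcal A$ at $I$ are the maximum and the mean of
$$\mathrm{EMD}(\mathcal A(I),\mathcal A(I-e)),\qquad e\in I.$$
Algorithms may be randomized and are defined on all instances. Approximation guarantees are in expectation. For vertex cover and independent set, the output must always be feasible.

## 3 Sensitivity Lower Bounds via Hidden Phases

Section 3.1 defines the random instance. Section 3.2 bounds the correlation between a function of that instance and the phases. Section 3.3 converts this into a sensitivity bound.

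### 3.1 The Instance Induced by Phases

Let $H=(V,E)$ be a hypergraph with $n$ vertices, $m$ edges and maximum degree at most $D$. Paths and cycles are taken in its vertex–edge incidence graph. The *girth* is the least number of edges of $H$ on a cycle. An *$\ell$-path* from $e_0$ to $e$ is a path $e_0,v_0,e_1,\dots,e_\ell,v_\ell,e$.

Let $\mathbb T=\mathbb R/\mathbb Z$. Each vertex $v$ receives an independent uniform phase $\psi_v\in\mathbb T^M$. A *site* of $v$ is a pair $a=(v,i)$ with $i\in[M]$, and $\partial_a$ is the derivative in the coordinate $\psi_v(i)$.

**Definition 3.1 (Phase model).** A *phase model* on $H$ assigns to each edge $e$ a smooth positive function $W_e$, of mean $1$, of the phases of its vertices. For parameters $\theta,\rho,\Lambda,B,p$ with $0<\rho<1$, we require:

- **(W1)** For each site $a$ of a vertex of $e$, there is a set $N_e(a)$, consisting of one site of each other vertex of $e$, such that $\partial_aW_e=-\sum_{b\in N_e(a)}\partial_bW_e$.
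- **(W2)** $|W_e-\theta|\le\rho W_e$.
- **(W3)** $|\partial_aW_e|\le\Lambda W_e$, $\ |W_e-1|\le B$, and $pW_e\le1/2$.

Given $\psi$, the random set $I\subseteq E$ contains each edge $e$ independently with probability $p_e=pW_e$.

For a real function $f$ of $I$, put
$$\mathrm{Inf}_e(f)=\mathbb E\big[\mathbf 1_{e\in I}\,|f(I)-f(I-e)|\big].$$

### 3.2 Expansion along Paths

**Lemma 3.2.** *Suppose that $H$ has girth greater than $\ell+1$, and that $f(I)$ does not depend on whether $e_0\in I$. Then*
$$\big|\mathbb E[(W_{e_0}-1)f(I)]\big|\le 2BM\Lambda\,\rho^\ell\sum_{e\ne e_0}\#\{\ell\text{-paths from }e_0\text{ to }e\}\cdot\mathrm{Inf}_e(f).$$

*Proof.* Let $F=\mathbb E[f(I)\mid\psi]$. This is a multilinear polynomial in the numbers $p_e$, and it does not involve $p_{e_0}$.

*Step 1: Create a derivative.* Order the sites of the vertices of $e_0$. Let $G_j$ be the conditional expectation of $W_{e_0}$ given the first $j$ of these coordinates. If $a$ is the $j$th site, then $G_j-G_{j-1}$ has mean zero in the coordinate $a$, and absolute value at most $2B$.

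Integrating in that coordinate gives a smooth periodic function $U_a$ of the phases in $e_0$, with $|U_a|\le2B$ and $-\partial_aU_a=G_j-G_{j-1}$. Summing over $a$ and integrating by parts gives
$$\mathbb E[(W_{e_0}-1)F]=\sum_a\mathbb E[U_a\,\partial_aF].\tag{1}$$

*Step 2: Move the derivative.* A *walk* of length $t$ is a sequence $\omega=(a_0,e_1,a_1,\dots,e_t,a_t)$ with the following properties: $a_j$ is a site of a vertex $v_j$; the sequence $e_0,v_0,e_1,\dots,e_t,v_t$ is a path; and $a_j\in N_{e_j}(a_{j-1})$ for $j\ge1$. Define
$$Q_\omega=U_{a_0}\prod_{j=1}^tp\,(W_{e_j}-\theta),\qquad F_\omega=\frac{\partial^tF}{\partial p_{e_1}\cdots\partial p_{e_t}},\qquad Z(\omega)=\mathbb E[Q_\omega\,\partial_{a_t}F_\omega].$$
The right side of (1) is the sum of $Z(\omega)$ over walks of length $0$.

By multilinearity, $F_\omega$ involves none of $p_{e_0},\dots,p_{e_t}$. Write $F_{\omega,e}=\partial F_\omega/\partial p_e$. The chain rule gives
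$$Z(\omega)=\sum_{e\ni v_t,\ e\notin\{e_0,\dots,e_t\}}\mathbb E\big[Q_\omega\;p\,\partial_{a_t}W_e\;F_{\omega,e}\big].\tag{2}$$

Suppose $t<\ell$. A vertex of $e$ other than $v_t$ lies in none of $e_0,\dots,e_t$, since otherwise there would be a cycle with at most $t+2\le\ell+1$ edges. So $Q_\omega$ does not depend on the phase of such a vertex.

By (W1), $\partial_{a_t}W_e=-\sum_{b\in N_e(a_t)}\partial_b(W_e-\theta)$. Integrating by parts in each $b$ turns the term for $e$ in (2) into
$$\sum_{b\in N_e(a_t)}\mathbb E\big[Q_\omega\;p\,(W_e-\theta)\;\partial_bF_{\omega,e}\big]=\sum_{b\in N_e(a_t)}Z(\omega,e,b).$$
By induction, (1) equals the sum of $Z(\omega)$ over walks of length $\ell$.

*Step 3: Bound the final terms.* Expand each such $Z(\omega)$ by (2). Let $\nabla_ef=f(I\cup\{e\})-f(I-e)$. Differentiating the product measure gives
$$Q_\omega F_{\omega,e}=U_{a_0}\,\mathbb E\Big[\nabla_ef\prod_{j=1}^\ell\chi_j\ \Big|\ \psi\Big],\qquad \chi_j=\frac{W_{e_j}-\theta}{W_{e_j}}\cdot\frac{\mathbf 1_{e_j\in I}-p_{e_j}}{1-p_{e_j}}.$$
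By (W2) and $p_{e_j}\le1/2$, we have $|\chi_j|\le\rho$.

Next, $p\,|\partial_{a_\ell}W_e|\le\Lambda p_e$. Also $\mathbb E[p_e|\nabla_ef|]=\mathrm{Inf}_e(f)$, because $\nabla_ef$ does not depend on whether $e\in I$. So the term for $(\omega,e)$ has absolute value at most $2B\Lambda\rho^\ell\,\mathrm{Inf}_e(f)$.

Each $\ell$-path from $e_0$ to $e$ arises from exactly $M$ pairs $(\omega,e)$, one for each site of $v_0$. The lemma follows. ∎

### 3.3 Average-Sensitivity Bound

Let $\mathcal A$ map subsets of $E$ to random assignments in $\Sigma^V$, and define
$$S=\frac1m\,\mathbb E\sum_{e\in I}\mathrm{EMD}(\mathcal A(I),\mathcal A(I-e)).$$
Since $|I|\le m$, the expected average sensitivity of $\mathcal A$ at $I$ is at least $S$.

**Theorem 3.3.** *Suppose that $H$ has girth greater than $\ell+1$, and that any two edges are joined by at most $K$ $\ell$-paths. For each $e$, let $\tau_e(x)\in[-1,1]$ depend only on the values of $x$ on $e$. Then, for $x=\mathcal A(I)$,*
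$$\left|\mathbb E\Big[\frac1{pm}\sum_{e\in I}\tau_e(x)-\frac1m\sum_{e\in E}\tau_e(x)\Big]\right|\le\underbrace{\frac1p\sqrt{\frac{n\ln|\Sigma|}m}+2Bp}_{\mathrm{err}}\ +\ 8BM\Lambda DK\,\rho^\ell S.$$

*Proof.* For fixed $\psi$ and a fixed assignment $x$, the sum $\sum_e(\mathbf 1_{e\in I}-p_e)\tau_e(x)$ is subgaussian with variance proxy $m/4$. The expected maximum of its absolute value over all $|\Sigma|^n$ assignments is therefore at most $\sqrt{mn\ln|\Sigma|}$. This accounts for the first term.

It remains to bound $\frac1m\sum_e\mathbb E[(W_e-1)g_e(I)]$, where $g_e(I)$ is the mean of $\tau_e(\mathcal A(I))$ over the coins of $\mathcal A$. Put $f_e(I)=g_e(I-e)$. We have $f_e=g_e$ unless $e\in I$, which has probability $p$. So replacing $g_e$ by $f_e$ costs at most $2Bp$.

Given $\psi$, the set $I-e$ is distributed as $I$ conditioned on $e\notin I$, an event of probability at least $1/2$. Hence $\mathrm{Inf}_{e'}(f_e)\le2\,\mathrm{Inf}_{e'}(g_e)$ for $e'\ne e$.

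Changing one variable changes at most $D$ of the tests $\tau_e$. An optimal coupling therefore gives
$$\sum_e|g_e(I)-g_e(I-e')|\le2D\cdot\mathrm{EMD}(\mathcal A(I),\mathcal A(I-e')).$$
Thus $\sum_e\sum_{e'\ne e}\mathrm{Inf}_{e'}(f_e)\le4DmS$. Applying Lemma 3.2 to each $f_e$ and summing gives the last term. ∎

**Corollary 3.4.** *Consider models as in Theorem 3.3 with $n\to\infty$ and all parameters other than $n,m,\ell$ fixed. Suppose that the edges of $H$ are constraints. Let $x^*$ be an assignment in which each $x^*_v$ is a function of $\psi_v$. Suppose that, for fixed $c,s\le1$ and $\xi>0$,*
$$\frac1m\sum_{e\in E}\mathbb E\big[W_e\,\mathbf 1[x^*\text{ satisfies }e]\big]\ge c+\xi,\qquad \mathrm{opt}(H)+\mathrm{err}\le s-\xi.$$
*Let $\mathcal A$ achieve expected value $s$ on every subinstance of $H$ with optimum at least $c$. Then $S=\Omega(\rho^{-\ell})$, and $\mathcal A$ has average sensitivity $\Omega(\rho^{-\ell})$ on one of these subinstances.*

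*Proof.* The second hypothesis forces $m=\Omega(n)$. Generate $I$ from the phases and from one independent uniform threshold per edge. Each of these $O(n)$ variables affects at most $D$ edges.

Apply McDiarmid's inequality to $|I|$ and to the number of constraints of $I$ satisfied by $x^*$. It shows that $\mathrm{opt}(I)\ge c$ with probability $1-e^{-\Omega(n)}$, and that $\mathbb E\big|\,|I|/(pm)-1\big|=o(1)$.

Let $\tau_e$ indicate that $e$ is satisfied. In Theorem 3.3, the first sum has mean at least $s-o(1)$, and the second is at most $\mathrm{opt}(H)$. Hence $S=\Omega(\rho^{-\ell})$. Instances with $\mathrm{opt}(I)<c$ contribute only $ne^{-\Omega(n)}$ to $S$. ∎

## 4 Sensitivity Lower Bounds from Explicit Phase Models

### 4.1 Integrality Gaps and General CSPs

Let $J$ have variable set $X$ and $r$ constraints. A *copy* of a constraint of $J$ replaces each of its variables $v$ by some $(v,i)\in X\times[N]$.

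**Lemma 4.1.** *Let $0<\eta\le1/2$ and let $d$ be a sufficiently large integer. For all large $N$, there is an instance $H$ on $X\times[N]$ consisting of between $(1-\eta)dN$ and $dN$ copies of each constraint of $J$. It has maximum degree $O(1)$, girth $\Omega(\log N)$, and $\mathrm{opt}(H)\le\mathrm{opt}(J)+4\eta$.*

*Proof.* Take $dN$ independent uniform copies of each constraint. The expected value of a fixed assignment is the expected value of some random assignment to $J$, so it is at most $\mathrm{opt}(J)$. If $d\ge|X|\ln|\Sigma|/\eta^2$, then Hoeffding's inequality and a union bound show that the optimum is at most $\mathrm{opt}(J)+\eta$ with probability $1-o(1)$.

Each variable of a given copy lies in at most $rd$ other copies in expectation. So the copy contains a variable of degree above $D$ with probability at most $krd/D$.

The expected number of cycles with $j$ edges is at most $(k^2rd)^j$. In expectation there are therefore $o(N)$ cycles with $j\le\log N/(2\log(k^2rd))$.

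For a large constant $D$, with positive probability we can remove all high degrees and short cycles by deleting at most $\eta dN$ copies. The optimum is then at most $(\mathrm{opt}(J)+\eta)/(1-\eta)\le\mathrm{opt}(J)+4\eta$. ∎

*Proof of Theorem 1.1.* We may assume $\varepsilon\le1$. Set $\eta=\varepsilon/8$.

*Encoding the LP solution.* Fix a rational optimal LP solution $(y_v,\mu_C)$ for $J$, with common denominator $M$. For each $v$, choose $\sigma_v:[M]\to\Sigma$ that maps the uniform distribution to $y_v$.

For a constraint $C$ on $(v_1,\dots,v_j)$, list $M$ tuples whose empirical distribution is $\mu_C$. Their $h$th entries have distribution $y_{v_h}$. So there are permutations $\pi_{C,h}$ of $[M]$ such that the $i$th tuple is
$$\big(\sigma_{v_1}(\pi_{C,1}(i)),\dots,\sigma_{v_j}(\pi_{C,j}(i))\big).$$

*The model.* Let $\kappa$ be a smooth probability density on $\mathbb T^M$ supported near $0$, and put
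$$w_j(z_1,\dots,z_j)=\int_{\mathbb T^M}\prod_{h=1}^j\kappa(z_h-z)\,dz.$$
For a copy $e=(u_1,\dots,u_j)$ of $C$, define
$$W_e=(1-\eta)\,w_j(\psi_{u_1}\circ\pi_{C,1},\dots,\psi_{u_j}\circ\pi_{C,j})+\eta.$$

The function $w_j$ is unchanged when the same vector is added to all its arguments. Hence $\sum_h\partial_{(u_h,\pi_{C,h}(i))}W_e=0$ for each $i$, which is (W1).

Let $W_{\max}$ bound all the $W_e$. Then (W2) holds with $\theta=\eta$ and $\rho=1-\eta/W_{\max}$. Since $W_e\ge\eta$, (W3) holds for some constants $\Lambda,B$ and every sufficiently small $p$.

*The planted assignment.* Identify $\mathbb T$ with $[0,1)$. For a copy $u$ of the variable $v$, let
$$x^*_u=\sigma_v\big(\arg\max_i\psi_u(i)\big).$$

Under the density $w_j$, the vectors $\psi_{u_h}\circ\pi_{C,h}$ are small perturbations of one uniform vector $z$. Choose the support of $\kappa$ so small that, with probability at least $1-\eta$, they all attain their maximum at the same index $i$ as $z$.

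The maximizing index of $z$ is uniform on $[M]$, and on this event $x^*$ restricted to $e$ is the $i$th tuple. Therefore
$$\mathbb E\big[W_e\,\mathbf 1[x^*\text{ satisfies }e]\big]\ge\Pr_{\mu_C}[C\text{ is satisfied}]-2\eta.$$
For any host from Lemma 4.1, the average of the right side is at least $c-3\eta$.

*Choosing the parameters.* First choose $p$ so that (W3) holds and $2Bp\le\eta$. Then choose $d$ so large that $\mathrm{err}\le2\eta$. Take the host with $N=\lfloor n/|X|\rfloor$, padded with isolated variables. It satisfies $\mathrm{opt}(H)+\mathrm{err}\le s+6\eta$.

Choose $\ell=\Theta(\log n)$ so that the girth exceeds $2\ell+2$. Two distinct $\ell$-paths with the same ends would contain a cycle with at most $2\ell+2$ edges, so $K=1$.

Corollary 3.4, applied with $c-\varepsilon$ and $s+\varepsilon$, gives average sensitivity $\Omega(\rho^{-\ell})=n^{\Omega(1)}$. ∎

For the lower bound in Corollary 1.2, choose $J$ with $s<\alpha c$, and then $\varepsilon$ with $s+\varepsilon\le\alpha(c-\varepsilon)$.

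### 4.2 Random Graphs and Max Cut

To reach the exponent $1/2$, we need paths almost as long as the girth. Such paths need not be unique, but in a random graph there are few of them between any two vertices.

**Lemma 4.2.** *Fix $\zeta\in(0,1)$ and a large constant $\Delta$, and let $\ell=\lfloor(1-\zeta)\log_\Delta n\rfloor$. For all large $n$, there is an $n$-vertex graph $H$ with maximum degree at most $\Delta^2$, girth greater than $\ell+1$, and $K=O_\zeta(1)$. Every vertex set $Y$ spans $\Delta|Y|^2/(2n)\pm O(n\sqrt\Delta)$ edges, with an absolute implied constant.*

*Proof.* Sample $G(n,\Delta/n)$. The edge counts hold with probability $1-o(1)$, by Bernstein's inequality and a union bound over $Y$.

In expectation, at most $n$ edges touch a vertex of degree above $\Delta^2$, and there are $O(\Delta^{\ell+1})=o(n)$ cycles of length at most $\ell+1$. So with probability at least $1/2-o(1)$, deleting at most $3n$ edges gives the degree and girth bounds. This preserves the edge counts.

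To bound $K$, fix vertices $u\ne v$ and grow a subgraph from $\{u,v\}$. Suppose that some $u$–$v$ path of length $\ell$ is not contained in the current subgraph. Then it contains an *ear*: a subpath with both ends in the subgraph, all of whose edges and inner vertices are new. Add this ear and repeat.

Let $t=\lceil3/\zeta\rceil$. The expected number of configurations with $t$ ears, over all $u,v$, is at most
$$n^2\Big((t\ell+2)^2\sum_{j\le\ell}n^{j-1}(\Delta/n)^j\Big)^t\le n^2\big(2(t\ell+2)^2n^{-\zeta}\big)^t=o(1).$$
So with probability $1-o(1)$, the process always stops after fewer than $t$ ears.

The resulting subgraph has cycle space of dimension less than $t$. Any two $u$–$v$ paths differ by an element of that space, so there are at most $2^t$ of them. Hence $K\le4\cdot2^t$. ∎

For this host, the edge counts give $m=(1/2+O(\Delta^{-1/2}))\Delta n$ and a maximum cut of value at most $1/2+O(\Delta^{-1/2})$. Thus, for Max Cut,
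$$\mathrm{opt}(H)+\mathrm{err}\le\tfrac12+O(\Delta^{-1/2}/p)+2Bp.\tag{3}$$
Below we take $M=1$ and let $W_{uv}$ be a function of $\psi_u-\psi_v$, so (W1) holds.

*Proof of the lower bound in Theorem 1.3.* For small $\eta>0$, let $\kappa\le1/\eta$ be a smooth even density on $\mathbb T$ supported in $[-\eta,\eta]$. For $0<\theta<1$, put
$$W_{uv}=(1-\theta)\,\kappa(\psi_u-\psi_v-\tfrac12)+\theta.\tag{4}$$
We may take $B=1/\eta$ and $\rho=1-\theta\eta$.

Choose $\theta=\eta$, $p=\eta^2$, $\Delta=\eta^{-6}$ and $\zeta=1/2$. Then (3) is $1/2+O(\eta)$. Plant the cut $\{u:\psi_u\in[0,1/2)\}$. Its weighted value in Corollary 3.4 is at least $(1-\eta)(1-2\eta)\ge1-3\eta$.

A $(1/2+\varepsilon)$-approximation achieves value $1/2+\varepsilon/2$ on graphs with optimum at least $1-\varepsilon/2$. Take $\eta$ to be a small constant multiple of $\varepsilon$. Corollary 3.4 gives average sensitivity
$$\Omega(\rho^{-\ell})=\Omega(e^{\eta^2\ell})=n^{\Omega(\varepsilon^2/\log(1/\varepsilon))}.\qquad∎$$

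*Proof of Theorem 1.4(1).* Let
$$W_{uv}=1-6\gamma\cos\big(2\pi(\psi_u-\psi_v)\big).$$
For small $\gamma$ we have $W_{uv}\ge1/2$, so we may take $\theta=1$, $\rho=12\gamma$ and $B=6\gamma$.

Choose $p=\gamma^{2\beta}$, $\Delta=\gamma^{-2-8\beta}$ and $\zeta=\beta$. Then (3) is $1/2+O(\gamma^{1+2\beta})$, which is less than $1/2+\gamma^{1+\beta}$ for small $\gamma$.

Plant $x^*_u=\operatorname{sign}\cos(2\pi\psi_u)$. We have $\mathbb E[x_u^*\cos2\pi\psi_u]=2/\pi$ and $\mathbb E[x_u^*\sin2\pi\psi_u]=\mathbb E[x_u^*]=0$. Hence
$$\mathbb E\Big[W_{uv}\,\frac{1-x^*_ux^*_v}2\Big]=\frac12+\frac{12\gamma}{\pi^2}>\frac12+\gamma.$$

Corollary 3.4 gives average sensitivity $\Omega(n^a)$, where
$$a=(1-\beta)\frac{\ln(1/(12\gamma))}{\ln\Delta}.$$
As $\gamma\to0$, this tends to $(1-\beta)/(2+8\beta)>1/2-3\beta$. ∎

### 4.3 Vertex Cover and Independent Set

*Proof of Theorem 1.5.* Use (4) with $p=\eta^2$, $\Delta=\eta^{-6}$ and $\zeta=1/2$ as before, but now with $\theta=\eta/\Delta$. We still have $\mathrm{err}=O(\eta)$, and $\rho<1$ is still a constant.

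Let $Y^*=\{u:\psi_u\in(\eta,1/2-\eta)\}$. On edges inside $Y^*$ we have $W=\theta$, so in expectation at most $p\theta m\le\eta n$ of them belong to $I$. Removing one endpoint of each shows that the expected independence number of $I$ is at least $(1/2-3\eta)n$.

Let $Y$ be the independent set that the algorithm outputs, or the complement of the cover that it outputs. Apply Theorem 3.3 with $\tau_e=\mathbf 1[e\subseteq Y]$. The sum over $I$ is zero. By Lemma 4.2, the average over $E$ is at least $(|Y|/n)^2-O(\Delta^{-1/2})$. Hence
$$\mathbb E\big[(|Y|/n)^2\big]\le O(\eta)+O_\eta(\rho^\ell S).$$

So either $S=\Omega_\eta(\rho^{-\ell})=n^{\Omega(1)}$, or $\mathbb E|Y|=O(\sqrt\eta)\,n$. For small $\eta$, the second alternative contradicts both approximation guarantees. ∎

## 5 Low-Sensitivity Algorithms for Max Cut

In this section $G$ has $n\ge2$ vertices, $m\ge1$ edges and degrees $d_u$. Primes refer to $G-e$.

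### 5.1 Semidefinite Programming with Square-Root Sensitivity

*Proof of the upper bounds in Theorem 1.4.* Let $\lambda=\eta/\ln n$. Among positive semidefinite matrices with unit diagonal, let $X$ maximize
$$\sum_{uv\in G}\frac{1-X_{uv}}2-\lambda\operatorname{tr}(X\ln X).$$

The trace term is nonnegative. Compare $X$ with the matrix of an optimal cut on the at most $2m$ non-isolated vertices, extended by the identity. Its trace term is at most $2m\ln n$. So the average of $(1-X_{uv})/2$ over the edges is at least $\mathrm{opt}(G)-2\eta$.

The maximizers $X$ and $X'$ are positive definite, because $t\ln t$ has slope $-\infty$ at $0$. By first-order optimality, the objective for $G$ is larger at $X$ than at $X'$ by at least $\lambda\operatorname{tr}X'(\ln X'-\ln X)$. The objective for $G-e$ is no larger at $X$ than at $X'$. The two objectives differ by a term in $[0,1]$, so
$$\operatorname{tr}X'(\ln X'-\ln X)\le1/\lambda.$$

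Expand the left side in the two eigenbases and use $a\ln(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$. This gives $\|\sqrt X-\sqrt{X'}\|_F^2\le1/\lambda$. The rows $z_u$ of $\sqrt X$ are unit vectors with Gram matrix $X$, and by Cauchy–Schwarz,
$$\sum_u\|z_u-z_u'\|_2\le\sqrt{n\ln n/\eta}.\tag{5}$$

Let $g$ be a standard Gaussian vector shared by both runs. Hyperplane rounding changes the side of $u$ with probability at most $\|z_u-z'_u\|_2$. It cuts $uv$ with probability at least $\alpha_{\rm GW}(1-X_{uv})/2$ [GW95]. Since $\mathrm{opt}(G)\ge1/2$, taking $\eta=\varepsilon/4$ proves the last statement of the theorem.

For item 2, take $\eta=\gamma/4$, so that $-X_{uv}$ has average at least $\gamma$. Following [CW04], set $L^2=4\ln(4/\gamma)$ and truncate $\langle g,z_u\rangle$ to a number $Y_u\in[-L,L]$. Given $g$, choose independent signs $x_u$ with means $Y_u/L$.

The truncation error has second moment at most $e^{-L^2/2}$. Hence $|\mathbb E[Y_uY_v]-X_{uv}|\le2e^{-L^2/4}=\gamma/2$, and the expected value is at least $1/2+\gamma/(4L^2)$.

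If both runs use the same uniform thresholds to choose the signs, then $x_u$ changes with probability at most $\|z_u-z'_u\|_2$. Now apply (5). ∎

### 5.2 Beating One Half with an Arbitrarily Small Exponent

We run a signed random walk from every vertex. Each vertex amplifies the signal it holds until it has received enough in total.

For small $\varepsilon>0$, set
$$\eta=32\varepsilon,\qquad\delta=2^{19}\eta\le1,\qquad q=1+\delta,\qquad T=\Big\lceil\frac5\eta\ln\frac{4n^\delta}\eta\Big\rceil=O(\log n)+O_\varepsilon(1).$$
Here $\|\cdot\|$ is the $\ell_q$ norm on $\mathbb R^n$, and $\mathbb E_u$ averages over vertices in proportion to degree.

Let $Pf(u)$ be the average of $(f(u)-f(v))/2$ over the neighbors $v$ of $u$, or $0$ if there are none. The operator $P$ is self-adjoint for $\langle a,b\rangle=\mathbb E_u[a(u)b(u)]$, with spectrum in $[0,1]$.

**The vectors.** Let $f_0(u)\in\mathbb R^n$ be $\eta$ times the $u$th basis vector. For $0\le t<T$, define
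$$A_t(u)=\sum_{s\le t}\|f_s(u)\|^q,\qquad r_t(u)=1+\eta(1-A_t(u))_+,\qquad g_t=r_tf_t,\qquad f_{t+1}=Pg_t.$$
By induction, $\|f_t(u)\|\le(1+\eta)^t$.

**The cut.** Take a unit-rate Poisson process on $[0,T)\times[n]\times(0,\infty)$, and give each point a random sign. Vertex $u$ *sees* the point $(s,w,z)$ if $z\le|g_{\lfloor s\rfloor}(u)_w|^q$. It takes the earliest point that it sees, and outputs the sign of that point times the sign of $g_{\lfloor s\rfloor}(u)_w$. If it sees no point, it outputs an independent random sign.

**Lemma 5.1.** *If $\mathrm{opt}(G)\ge1-\varepsilon$, then this cut has expected value at least $33/64$.*

*Proof.* *Step 1: Neighbors have nearly opposite vectors.* For reals $a,b$, put $\mathfrak m=\max(|a|,|b|)$. The second derivative of $|x|^q$ is at least $\delta\mathfrak m^{q-2}$ on $[-\mathfrak m,\mathfrak m]$. Hence
$$\Big|\frac{a-b}2\Big|^q\le\frac{|a|^q+|b|^q}2-\frac\delta8\,\mathfrak m^{q-2}(a+b)^2.$$

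For an edge $uv$, let $\mathcal E_t(uv)$ be the sum of $\mathfrak m^{q-2}(a+b)^2$ over the coordinate pairs $(a,b)$ of $(g_t(u),g_t(v))$, omitting pairs $(0,0)$. Let $\Phi_t=\mathbb E_u\|f_t(u)\|^q$. By convexity,
$$\Phi_{t+1}\le\Phi_t+3\eta\,\mathbb E_u\big[\mathbf 1_{A_t(u)<1}\|f_t(u)\|^q\big]-\frac\delta8\,\mathbb E_{uv}\mathcal E_t(uv).$$
For each $u$, the bracketed terms sum over $t$ to at most $1$. Since $\Phi_0\le\eta$, we get
$$\Phi_T\le4\eta\le1,\qquad\mathbb E_{uv}\sum_t\mathcal E_t(uv)\le\frac{32\eta}\delta=2^{-14}.\tag{6}$$

*Step 2: Many vertices receive signal.* We claim that
$$\mathbb E_u\min(A_{T-1}(u),1)\ge1/8.\tag{7}$$
Suppose not, so that $\mathbb E_ur_{T-1}(u)\ge1+7\eta/8$.

Let $R_t$ be multiplication by $r_t$, and put $[a,b]=\langle a,Pb\rangle$. For this semidefinite form, the operators $H_t=R_tP$ are self-adjoint and positive semidefinite. They are nonincreasing in $t$, because $r_t$ is.

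Let $x\in\{\pm1\}^n$ be an optimal cut. Then $Px(u)$ is $x_u$ times the fraction of edges at $u$ that are cut. So $[x,x]\in[1/2,1]$, and
$$\frac{[x,H_{T-1}x]}{[x,x]}\ge\mathbb E_ur_{T-1}(u)-4\varepsilon\ge1+\frac{3\eta}4=:\lambda.$$

By Cauchy–Schwarz, applying a positive semidefinite operator to a vector does not decrease its Rayleigh quotient. It also multiplies the length by at least that quotient. Therefore $y=H_0\cdots H_{T-1}x$ satisfies $[y,y]\ge\lambda^{2T}/2$.

On the other hand, $y=U^*x$, where $U=PR_{T-1}\cdots PR_0$ has rows $f_T(u)/\eta$ and the adjoint is taken for $\langle\cdot,\cdot\rangle$. Hence $\mathbb E_u|y(u)|\le\mathbb E_u\|f_T(u)\|_1/\eta$, which is at most $n^\delta/\eta$ by (6). Also $\|y\|_\infty\le(1+\eta)^T$. Thus
$$\lambda^{2T}/2\le\langle y,y\rangle\le(1+\eta)^Tn^\delta/\eta.$$
Since $\lambda^2/(1+\eta)\ge1+\eta/4\ge e^{\eta/5}$, this contradicts the choice of $T$.

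*Step 3: Rounding.* Fix an edge $uv$. During $[t,t+1)$, points seen by $u$ or $v$ arrive at rate $h_t=\sum\mathfrak m^q$, where the sum is over coordinate pairs. Call such a point *bad* unless both vertices see it and their coordinates have opposite signs.

Let $\phi(a)=\operatorname{sign}(a)|a|^q$. Bad points arrive at rate at most
$$\sum|\phi(a)+\phi(b)|\le2\sum\mathfrak m^{q-1}|a+b|\le2\sqrt{h_t\,\mathcal E_t(uv)}.$$

Let $\pi_t\le h_t$ be the probability that the earliest point seen by $u$ or $v$ arrives in $[t,t+1)$. Since $\sum_t\pi_t\le1$, that point is bad with probability at most
$$2\sum_t\pi_t\sqrt{\mathcal E_t(uv)/h_t}\le2\Big(\sum_t\mathcal E_t(uv)\Big)^{1/2}.$$
By (6), the average of this over the edges is at most $1/64$.

The probability that neither vertex sees a point is at most $e^{-A_{T-1}(u)}\le1-\frac12\min(A_{T-1}(u),1)$. By (7), its average is at most $15/16$.

The edge is cut if the earliest point is not bad, and is cut with probability $1/2$ if there is no point. So the expected value is at least $1-15/32-1/64=33/64$. ∎

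**Lemma 5.2.** *With shared randomness, the cuts $x,x'$ for $G,G-e$ satisfy*
$$\mathbb E\sum_ud_u\mathbf 1[x_u\ne x'_u]=O_\varepsilon(n^{O(\sqrt\varepsilon)}).$$

*Proof.* Put $\Delta_t(u)=\|f_t(u)-f'_t(u)\|$ and $E_t=\sum_ud_u\Delta_t(u)$.

The multiplier $r_t(u)$ is unchanged if each summand of $A_t(u)$ is capped at $1$. Hence $|r_t(u)-r'_t(u)|\le2\eta\sum_{s\le t}\Delta_s(u)$. If the two multipliers differ, then $\|f_t(u)\|<1$ in at least one run. Therefore
$$\|g_t(u)-g'_t(u)\|\le(1+\eta)\Delta_t(u)+2\eta\sum_{s\le t}\Delta_s(u).\tag{8}$$

The operator $P$ does not increase the degree-weighted sum of norms. Replacing $P$ by $P'$ affects only the endpoints $u$ of $e$, each by $O((1+\eta)^t/d_u)$. So
$$E_{t+1}\le(1+\eta)E_t+2\eta\sum_{s\le t}E_s+O((1+\eta)^t).$$
Since $E_0=0$, induction gives $E_t=O(\nu^t/\sqrt\eta)$ with $\nu=1+3\sqrt\eta$.

The output at $u$ changes only if some point is seen in just one run, or is seen in both with different signs. By Hölder's inequality, the expected number of such points is at most
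$$\sum_t\sum_w|\phi(g_t(u)_w)-\phi(g'_t(u)_w)|\le4\sum_t(1+\eta)^{t+1}\|g_t(u)-g'_t(u)\|.$$
Summing with weights $d_u$ and using (8) gives $O_\varepsilon(T\nu^{2T})=O_\varepsilon(n^{O(\sqrt\varepsilon)})$. ∎

*Proof of the upper bound in Theorem 1.3.* Compute $x$ as above. Output it with probability $(2\,\mathrm{val}_G(x)-1)_+$, and otherwise output a uniformly random cut. In either case, put isolated vertices on a fixed side.

The expected value is $1/2+2\,\mathbb E[(\mathrm{val}_G(x)-1/2)_+^2]$. This is always at least $1/2$. By Lemma 5.1, it is at least $1/2+2^{-11}$ when $\mathrm{opt}(G)\ge1-\varepsilon$. So the ratio is at least $1/2+\varepsilon/2$, and we rescale $\varepsilon$.

Deleting $e$ changes the probability of outputting $x$ by at most $\frac2m\big(1+\sum_ud_u\mathbf 1[x_u\ne x'_u]\big)$. A different decision affects at most $2m$ vertices. Lemma 5.2 now bounds the sensitivity. ∎

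## 6 Constant-Depth Circuits

Boppana [Bop97] proved that a circuit of size $L$ and fixed depth $h\ge2$ has total influence $O((\log L)^{h-1})$ under uniform inputs.

*Proof of Corollary 1.6.* Use the model from the proof of Theorem 1.1, and hardwire the constraint list to be $H$. Corollary 3.4 gives $S=\Omega(n^\delta)$.

Given $\psi$, generate $I$ in two stages. First mark each edge $e$ with probability $2p_e\le1$. Then keep each marked edge with probability $1/2$.

Fix $\psi$, the marks and the coins of the circuit. Each of the $O(n)$ output bits is now a function of uniform bits, computed in depth $h$ and size $L$. Couple the outputs on $I$ and $I-e$ by using the same coins. Boppana's bound gives $mS=O(n(\log L)^{h-1})$.

Since $m=\Omega(n)$, we conclude that $(\log L)^{h-1}=\Omega(n^\delta)$. ∎

## Appendix A: Proof of the Upper Bound in Corollary 1.2

Fix a small $\eta>0$. Constants in $O(1)$ may depend on $\Gamma$ and $\eta$; those in $O(\eta)$ depend only on $\Gamma$. Let $I$ have $m$ constraints and degrees $d_v$. Isolated variables receive a fixed value.

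**Solving the LP.** Let $h_C(y)$ be the largest probability of satisfying $C$ over distributions with marginals $(y_v)_{v\in C}$. This function is concave and Lipschitz, and $\max_y\sum_Ch_C(y)=m\cdot\mathrm{lp}(I)$. Replace it by a Moreau envelope $g_C$. This is a concave function within $\eta$ of $h_C$, whose gradient is bounded and $L$-Lipschitz for some $L=O(1)$.

Start from uniform distributions, and repeat the following simultaneous update $T=\lceil kL/\eta\rceil$ times:
$$y_v\leftarrow\Pi\Big(y_v+\frac1{Ld_v}\sum_{C\ni v}\nabla_vg_C(y)\Big).$$
Here $\Pi$ is Euclidean projection onto the simplex.

This is projected gradient ascent in the norm $(\sum_vd_v\|y_v\|_2^2)^{1/2}$. In that norm, $\sum_Cg_C$ is $L$-smooth and the domain has squared diameter at most $2km$. After $T$ steps, the error is at most $L/(2T)$ times the squared diameter [BT09, Theorem 3.1]. Hence $\sum_Ch_C(y)\ge(\mathrm{lp}(I)-3\eta)m$.

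Compare the runs on $I$ and $I-e$, and let $E_t=\sum_vd_v\|y_v-y'_v\|_2$ after $t$ steps. Projection is nonexpansive. Dropping one gradient changes the average at each $v\in e$ by $O(1/d_v)$. Thus $E_{t+1}\le(k+1)E_t+O(1)$, and $E_T=O(1)$.

**Rounding.** Partition $\mathbb R^\Sigma$ by a randomly shifted grid of side $\eta$. Give each variable an independent uniform tag in $[\lceil1/\eta\rceil]$. The *class* of $v$ consists of its tag and the cell containing $y_v$. There are $O(1)$ possible classes.

In expectation, all but an $O(\eta)$ fraction of the constraints have distinct tags. These constraints form an instance whose variables are the classes. Giving each class the distribution $y_v$ of one of its members changes each $h_C$ by $O(\eta)$. By the definition of $\alpha_\Gamma$, the best assignment that is constant on classes has expected value at least $\alpha_\Gamma\,\mathrm{lp}(I)-O(\eta)$ on $I$.

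Let $Q=O(1)$ be the number of maps from classes to $\Sigma$. Choose one by the exponential mechanism [MT07], with probability proportional to $\exp(\mathrm{val}_I\cdot\ln Q/\eta)$. This loses at most $\eta$ in expected value. Since $\mathrm{opt}(I)\ge|\Sigma|^{-k}$, the ratio is $\alpha_\Gamma-O(\eta)$.

**Sensitivity.** Use the same shift and tags in both runs. Let $Z$ be the total degree of the variables that change class. Then $\mathbb E Z=O(E_T/\eta)=O(1)$.

The value of each map changes by at most $(1+Z)/m$. So the two chosen maps can be coupled to differ with probability $O((1+Z)/m)$. If they differ, at most $km$ variables change. Otherwise, at most $Z+k$ change. The sensitivity is therefore $O(1)$. ∎
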